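# The sharp rate of convergence of Calabi–Yau metrics on crepant resolutions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a compact Kähler manifold of dimension $n\ge2$ with trivial canonical bundle. Fix a norm on $H^{1,1}(X,\mathbb R)$. For a Kähler class $\beta$, let $\omega_\beta$ be its Ricci-flat metric, $d_\beta$ the distance, and $X_\beta=(X,d_\beta)$.

Let $\pi:X\to Y$ be a bimeromorphic morphism onto a normal projective variety, $L$ an ample line bundle on $Y$, and $\alpha=\pi^*c_1(L)$. Then $X$ is projective and $\pi$ is crepant. Let $\omega_Y\in c_1(L)$ be the singular Ricci-flat metric of [EGZ].

### Known results

As $\beta\to\alpha$, the metrics $\omega_\beta$ converge to $\omega_Y$ locally smoothly over $Y_{\rm reg}$, and $X_\beta$ converges in the Gromov–Hausdorff sense to the completion of $(Y_{\rm reg},\omega_Y)$ [To, RZ, CT].

Song [S1] proved that this completion is homeomorphic to $Y$ when $\pi$ is a small resolution of a nodal threefold. He later proved this for all crepant resolutions, and showed that the metric regular set is $Y_{\rm reg}$ [S2]. We denote the completion by $(Y,d_Y)$. Further work has gone in three directions.

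* After [Sz, FGS], Guo–Song–Sturm [GSS1] proved the homeomorphism and the RCD property for all compact klt Kähler–Einstein spaces.
* Bi-Hölder comparisons of singular canonical metrics with ambient metrics are proved in [LTZ, GSS2]. Stability of distances within a fixed Kähler class is proved in [GSS3].
* For isolated conical singularities [HS, JZ], gluing gives detailed descriptions of nearby smooth metrics [Ch, AS, Be].

To my knowledge, no rate for $X_\beta\to Y$ was known outside situations where the metrics can be constructed by gluing.

### New results

We determine the rate in every dimension, with no assumption on the singularities of $Y$. Put
$$E(\beta)=\sup_{x,x'\in X}\big|d_\beta(x,x')-d_Y(\pi x,\pi x')\big|.$$
For $y\in Y_{\rm reg}$, let $\ell_Y(y)$ be the largest $\rho\le1$ such that $B(y,\rho)\subset Y_{\rm reg}$ and $|\mathrm{Rm}|\le\rho^{-2}$ on this ball.

**Theorem A.** *There are $t_0,C>0$ such that the following hold for every Kähler class $\beta$ with $t=|\beta-\alpha|\le t_0$.*

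1. *$E(\beta)\le C\sqrt t$. In particular, $d_{GH}(X_\beta,Y)\le C\sqrt t$, and every fibre of $\pi$ has $d_\beta$-diameter at most $C\sqrt t$.*
2. *$|\omega_\beta-\omega_Y|_{\omega_Y}\le Ct\,\ell_Y^{-2}$ wherever $\ell_Y\ge C\sqrt t$.*
3. *If $W$ is an irreducible component of a fibre of $\pi$, of dimension $k\ge1$, then $E(\beta)\ge C^{-1}\big(\int_W\beta^k\big)^{1/2k}$.*

*Consequently, if $\pi$ is not an isomorphism and $\gamma$ is a Kähler class, then for small $t>0$*
$$C_\gamma^{-1}\sqrt t\le E(\alpha+t\gamma)\le C_\gamma\sqrt t .$$

At the cost of a logarithm, the estimate is uniform on the nef and big cone. It then needs neither projectivity nor a contraction.

**Theorem B.** *Let $\mathcal K\subset H^{1,1}(X,\mathbb R)$ be a compact set of nef classes of positive volume. For Kähler classes $\beta,\beta'\in\mathcal K$ with $t=|\beta-\beta'|\le\frac12$,*
$$d_{GH}(X_\beta,X_{\beta'})\le C_{\mathcal K}\sqrt{t\log(1/t)}.$$

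I do not know whether this logarithm can be removed. The exponent $1/2$ is optimal for the Gromov–Hausdorff distance itself, already in the setting of [S1].

**Corollary C.** *If $\pi$ is a small resolution of a singular nodal threefold and $\gamma$ is a Kähler class, then $d_{GH}(X_{\alpha+t\gamma},Y)$ lies between two positive multiples of $\sqrt t$ for small $t$.*

The proof has two main new ingredients. Proposition 1 converts a scale-invariant bound on the variation of a Ricci-flat Kähler metric into a distance estimate with no logarithmic loss. Proposition 8 is a doubling estimate for holomorphic functions on $Y$, uniform in the point and the scale, and it supplies that bound.

## 2. Standard tools

Put $m=2n$, and write $\operatorname{av}_B$ for the average over $B$. All smooth metrics below are Ricci-flat, with diameter less than $D$ and volume at least $1/D$, for a fixed $D\ge1$. This holds for $\omega_\beta$ when $\beta$ is bounded and $\beta^n$ is bounded below [To]. All the $\omega_\beta$ have the same normalized volume measure $\mu$.

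By Bishop–Gromov, balls of radius $\rho\le D$ have volume comparable to $\rho^m$. We use the Cheng–Yau gradient estimate, the mean value inequality, the segment inequality [CC], and the following facts. Their constants depend only on $n$ and $D$.

* There are cutoffs $\chi$, equal to $1$ on $B(x,\rho)$ and supported in $B(x,2\rho)$, with $\rho|\nabla\chi|+\rho^2|\Delta\chi|\le C$ [CC].
* (Weak Harnack.) If $v\ge0$ and $\Delta v\le A$ on $B(x,2\rho)$, with $A\ge0$, then $\operatorname{av}_{B(x,\rho)}v\le C(\inf_{B(x,\rho)}v+A\rho^2)$.
* (Li–Yau.) The kernel of $P_\tau=e^{\tau\Delta}$ satisfies $p_\tau+\sqrt\tau|\nabla p_\tau|\le C\tau^{-m/2}e^{-d^2/5\tau}$ for $\tau\le D^2$. The gradient of the Green function is at most $Cd^{1-m}$.
* (Bakry–Ledoux [BL].) For Lipschitz $u$,
$$|\nabla P_\tau u|^2+\tfrac{2\tau}{m}(\Delta P_\tau u)^2\le P_\tau|\nabla u|^2.\tag{1}$$

The curvature radius
$$\ell(x)=\sup\{\rho\le1:|\mathrm{Rm}|\le\rho^{-2}\text{ on }B(x,\rho)\}$$
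is $1$-Lipschitz. At scale $\ell(x)$, the metric near $x$ has bounded geometry of all orders. If $B(x,\rho)$, $\rho\le 1$, has almost Euclidean volume, then $\ell(x)\ge c\rho$ [An]. Cheeger and Naber [CN] proved
$$\operatorname{av}_{B(x,\rho)}\ell^{-q}\le C_q\,\rho^{-q}\qquad(0<q<4,\ \rho\le D).\tag{2}$$
In particular, $P_\tau(\ell^{-2})\le C/\tau$ for $\tau\le D^2$.

We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

## 3. A comparison theorem

**Proposition 1.** *Let $g_s$, $0\le s\le1$, be a smooth path of Ricci-flat Kähler metrics on $X$ as in §2. Suppose that, for some $r>0$,*
$$|\dot g_s|_{g_s}\le(r/\ell_s)^2+(r/\ell_s)^3.\tag{3}$$
*Then the following hold with $C=C(n,D)$.*

(a) *Wherever $\max(\ell_0,\ell_1)\ge Cr$, we have $C^{-1}\ell_0\le\ell_1\le C\ell_0$ and $|g_1-g_0|_{g_0}\le Cr^2\ell_0^{-2}$.*

(b) *There is a set $G\subset X$, which is $Cr$-dense for both $d_0$ and $d_1$, such that $|d_1-d_0|\le Cr$ on $G\times G$.*

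*Proof.* We may assume that $r$ is small.

**Step 1: proof of (a).** Fix $x$. Put $R=c_*\ell_0(x)$, with $c_*$ so small that $B_0(x,R)$ has very nearly Euclidean volume, and assume $R\ge r$. Consider
$$\Phi(s)=R^{-m}\int_X(1-d_s(x,y)/R)_+\,d\mathrm{vol}_s(y).$$
By Bishop–Gromov and [An], there are $\epsilon_0,c_1\in(0,\frac12)$ such that $\ell_s(x)\ge2c_1R$ whenever $\Phi(s)$ is within $2\epsilon_0$ of its Euclidean value. Choose $c_*$ so that $\Phi(0)$ is within $\epsilon_0$ of that value.

Off the cut locus, $|\partial_sd_s(x,y)|$ is bounded by the integral of $|\dot g_s|$ along the minimal geodesic. Volume comparison in polar coordinates therefore gives
$$|\Phi'(s)|\le\frac CR\int_{B_s(x,R)}|\dot g_s|\,d_s(x,\cdot)^{1-m}.$$
As long as $\ell_s(x)\ge c_1R$, the right side is at most $C(r/R)^2$. To see this, use (3) pointwise on $B_s(x,c_1R/2)$, and use (2) and (3) on the rest of the ball.

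If $R/r$ is large, continuity now gives $\ell_s(x)\ge c_1R$ for all $s$. Reversing the path and integrating (3) proves (a).

**Step 2: the set $G$.** First consider a single metric. By (2), the set $\{\ell\ge r\}$ is $C_1r$-dense. We claim that any two of its points $x,y$ are joined by a curve of length at most $Cd(x,y)$ inside $\{\ell\ge c_2r\}$, where $c_2=c_2(n,D)$.

If $d(x,y)\le r/2$, use a minimal geodesic. If $r/2\le d(x,y)\le(2C_1+1)r$, the segment inequality and (2) give a minimal geodesic from $B(x,r/2)$ to $B(y,r/2)$ along which $\int\ell^{-2}\le C/r$. Since $\ell$ is $1$-Lipschitz, $\ell\ge c_2r$ along it. In general, divide a geodesic into pieces of length between $r/2$ and $r$, and move the division points into $\{\ell\ge r\}$. This proves the claim.

Write $g,d,\ell,\omega$ for the data at $s=0$ and $g',d',\ell',\omega'$ for those at $s=1$. Norms, balls and operators now refer to $g$. Enlarge $r$ by a fixed factor, so that (a) applies wherever $\max(\ell,\ell')\ge c_2r$ and gives $\frac12g\le g'\le2g$ there. Set
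$$G=\{\min(\ell,\ell')\ge r\},\qquad\theta=\omega'-\omega.$$
For some constant $K$, the set $G$ contains $\{\ell\ge Kr\}$ and $\{\ell'\ge Kr\}$. So it is $Cr$-dense for both metrics. By the claim, $d$ and $d'$ are uniformly bi-Lipschitz on $G$.

On $\{\ell\ge2Kr\}$ we have
$$|\theta|\le Cr^2\ell^{-2},\qquad|\nabla\operatorname{tr}_\omega\theta|\le Cr^3\ell^{-4}.\tag{4}$$
The first bound is (a). Interior estimates for uniformly equivalent Ricci-flat Kähler metrics give $|\nabla^2\theta|\le C\ell^{-2}$, so $|\nabla\theta|\le Cr\ell^{-2}$ by interpolation. Since $\omega'^n/\omega^n$ is constant, $g'^{i\bar j}\nabla\theta_{i\bar j}=0$. Hence $|\nabla\operatorname{tr}\theta|\le C|\theta||\nabla\theta|$, which gives the second bound.

**Step 3: a rough estimate.** Fix $x\in G$. Extend $d'(x,\cdot)|_G$ to a function $u=u_x$ on $X$ that is $C$-Lipschitz for $d$. Almost everywhere on $\{\ell>Kr\}$,
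$$2|\nabla u|^2=2\,du(\nabla u)\le1+g'(\nabla u,\nabla u).$$
Therefore
$$|\nabla u|^2\le1+\theta(\nabla u,J\nabla u)\ \text{ on }\{\ell>Kr\},\qquad|\nabla u|^2\le1+Cr^2\ell^{-2}\ \text{ on }X.\tag{5}$$
By (1), $P_{w^2}u$ is $(1+Cr^2/w^2)$-Lipschitz, and it differs from $u$ by at most $Cw$. For $y\in G$, take $w=r^{2/3}d(x,y)^{1/3}$, and then exchange the two metrics. This gives $|d'-d|\le Cr^{2/3}d^{1/3}$ on $G\times G$. Thus
$$|u-d(x,\cdot)|\le Cr^{2/3}\sigma^{1/3}\quad\text{on }B(x,2\sigma),\qquad\sigma\ge r.\tag{6}$$

**Step 4: almost splitting.** Let $y\in G$, and let $\xi$ be a unit speed minimal geodesic from $x$ to $y$. Fix a large constant $\lambda_0$. By Step 2 we may assume $d(x,y)\ge2\lambda_0r$. For $\lambda_0r\le\sigma\le d(x,y)/2$, put
$$\lambda=\frac\sigma r,\qquad a=\frac1{240m},\qquad w=r\lambda^{1/2-a},\qquad R=r\lambda^{1/2+a},\qquad\delta=\lambda^{-1/6}.$$
Write $z=\xi(\sigma)$ and $B_\rho=B(z,\rho)$. The goal of Steps 4 and 5 is
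$$P_{w^2}|\nabla u|^2(z)\le1+C(r/R)^2.\tag{7}$$
This improves on the bound $1+C(r/w)^2$ that follows from (5).

We begin as in the Cheeger–Colding almost splitting argument. Let $b=d(x,\cdot)$ and $e=b+d(y,\cdot)-d(x,y)$. Then $e\ge0$, $e(z)=0$ and $R/\sigma\le\delta$. On $B_{32R}$, both distance functions have Laplacian at most $C_2/\sigma$, and $|u-b|\le C\delta R$ by (6).

Weak Harnack gives $\operatorname{av}_{B_{16R}}e\le CR^2/\sigma$. Testing the inequality of measures
$$0\le C_2/\sigma-\Delta b\le2C_2/\sigma-\Delta e$$
against a cutoff gives $|\Delta b|(B_{8R})\le CR^m/\sigma$.

Let $h$ be the harmonic function on $B_{8R}$ with boundary values $b$. Then $|h-b|\le16R$, and $|\nabla h|\le C$ on $B_{4R}$. Moreover,
$$\int_{B_{8R}}|\nabla(b-h)|^2\le\sup|b-h|\cdot|\Delta b|(B_{8R})\le C\delta R^m.$$
Now test the two identities
$$2|\nabla^2h|^2=\Delta(|\nabla h|^2-1),\qquad|\nabla(u-b)|^2=|\nabla u|^2-1-2\langle\nabla(u-b),\nabla b\rangle$$
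against a cutoff supported in $B_{4R}$. Integrating by parts and using (2) and (5), we obtain
$$R^2\operatorname{av}_{B_{2R}}|\nabla^2h|^2\le C\delta^{1/2},\qquad\operatorname{av}_{B_{2R}}|\nabla u-\nabla h|^2\le C\delta.\tag{8}$$

**Step 5: the component of $\theta$ in the splitting direction is almost harmonic.** Let $\nu=\delta^{1/10}$. For $\lambda_0$ large, $\nu R\ge2Kr$. Choose a Lipschitz function $0\le\zeta\le1$ that vanishes on $\{\ell\le\nu R\}$, equals $1$ on $\{\ell\ge2\nu R\}$, and satisfies $|\nabla\zeta|\le(\nu R)^{-1}$. Put
$$V=\zeta\nabla h,\qquad Q=\theta(V,JV),\qquad\mathcal E=|\theta||V||\nabla V|+|V|^2|\nabla\operatorname{tr}\theta|.$$
We claim that
$$\Big|\int Q\,\Delta\varphi\Big|\le C\int|\nabla\varphi|\,\mathcal E\qquad\text{for }\varphi\in C_c^\infty(B_{2R}).\tag{9}$$
Let $\equiv$ denote equality up to terms bounded by $C\int|\nabla\varphi||\theta||V||\nabla V|$. In unitary frames, three integrations by parts and $d\theta=0$ give
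$$\begin{aligned}
\int\varphi_{k\bar k}\theta_{i\bar j}V^i\bar V^j
&\equiv-\int\varphi_{\bar k}(\nabla_k\theta_{i\bar j})V^i\bar V^j
=-\int\varphi_{\bar k}(\nabla_i\theta_{k\bar j})V^i\bar V^j\\
&\equiv\int\varphi_{i\bar k}\theta_{k\bar j}V^i\bar V^j
\equiv-\int\varphi_i(\nabla_{\bar k}\theta_{k\bar j})V^i\bar V^j\\
&=-\int\varphi_i(\nabla_{\bar j}\operatorname{tr}\theta)V^i\bar V^j.
\end{aligned}$$
This proves (9).

By (2) with $q=7/2$, the support of $\nabla\zeta$ has relative volume at most $C\nu^{7/2}$ in $B_{2R}$. Together with (4), (8) and $r/R\le\delta^3$, this gives
$$R\operatorname{av}_{B_{2R}}\mathcal E\le C\frac{r^2}{R^2}\Big(\nu^{1/2}+\nu^{-2}\delta^{1/4}+\nu^{-4}\frac rR\Big)\le C\frac{r^2}{R^2}\delta^{1/20}.\tag{10}$$
By (5), we have $|\nabla u|^2-1\le Q+\mathcal F$ on $B_{2R}$, where
$$\mathcal F=Cr^2\ell^{-2}\mathbf 1_{\{\ell<2\nu R\}}+Cr^2(\nu R)^{-2}|\nabla u-\nabla h|.$$
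Using (2) with $q=3$, and (8),
$$\operatorname{av}_{B_{2R}}\mathcal F\le C\frac{r^2}{R^2}\big(\nu+\nu^{-2}\delta^{1/2}\big)\le C\frac{r^2}{R^2}\delta^{1/20}.\tag{11}$$

The exponent $a$ was chosen so that $(R/w)^m\delta^{1/20}=1$. Let $\chi$ be a cutoff equal to $1$ on $B_R$ and supported in $B_{2R}$. Then
$$|\nabla u|^2-1\le\chi Q+\chi\mathcal F+C(1-\chi)r^2\ell^{-2}.$$
Apply $P_{w^2}$ and evaluate at $z$. The second term contributes at most $C(r/R)^2$, by (11) and $p_{w^2}\le Cw^{-m}$. So does the third, by the Gaussian bound and (2) on dyadic annuli.

For the first term, write $p_\tau=p_\tau(z,\cdot)$. Then
$$P_{w^2}(\chi Q)(z)=P_{R^2}(\chi Q)(z)-\int_{w^2}^{R^2}\!\!\int Q\big[\Delta(\chi p_\tau)-2\langle\nabla\chi,\nabla p_\tau\rangle-p_\tau\Delta\chi\big]\,d\tau.$$
We have $\operatorname{av}_{B_{2R}}|Q|\le C(r/R)^2$, and $p_\tau+R|\nabla p_\tau|\le CR^{-m}$ outside $B_R$. So all terms other than the one containing $\Delta(\chi p_\tau)$ are $O(r^2/R^2)$. By (9) and (10), that term is bounded by
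$$Cw^{1-m}\int_{B_{2R}}\mathcal E\le C(r/R)^2.$$
This proves (7).

**Step 6: conclusion.** Let $U(\sigma)=(P_{w(\sigma)^2}u)(\xi(\sigma))$. Both $(r/R)^2$ and $(dw/d\sigma)^2$ are at most $\lambda^{-1-2a}$. By Cauchy–Schwarz, (1) and (7),
$$\frac{dU}{d\sigma}\le\Big(1+2m\Big(\frac{dw}{d\sigma}\Big)^2\Big)^{1/2}\big(P_{w^2}|\nabla u|^2\big)^{1/2}\le1+C(\sigma/r)^{-1-2a}.$$
Since $U(\lambda_0r)\le Cr$, we get $P_{w^2}u_x\le\frac12d(x,y)+Cr$ at the midpoint of $\xi$. The same holds for $u_y$, at the same point and with the same $w$.

On $G$ we have $u_x+u_y\ge d'(x,y)$, so on $X$ we have $u_x+u_y\ge d'(x,y)-Cr$. Hence $d'(x,y)\le d(x,y)+Cr$. Exchanging the two metrics proves (b). ∎

## 4. Harmonic forms and the proof of Theorem B

Along a segment of Kähler classes $\beta_s$, the form $\dot\omega_{\beta_s}$ is closed and has constant trace. It is therefore the harmonic representative of $\dot\beta_s$. Fix a Kähler form $\vartheta$ on $X$.

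**Lemma 2.** *Suppose that $\omega=\omega_\beta$ satisfies*
$$\rho^2\operatorname{av}_{B(x,\rho)}\operatorname{tr}_\omega\vartheta\le M(1+R/\rho)\qquad(x\in X,\ \rho\le D).\tag{12}$$
*Then every harmonic real $(1,1)$-form $\eta$ satisfies*
$$|\eta|_\omega\le CM\,|[\eta]|\,(\ell^{-2}+R\ell^{-3}).$$

*Proof.* Assume $|[\eta]|=1$, and write $\eta=\eta_0+dd^cv$ with $-C\vartheta\le\eta_0\le C\vartheta$. The trace of $\eta$ is constant, equal to the mean of $\operatorname{tr}_\omega\eta_0$. So $|\eta_0|_\omega$ and $|\Delta v|$ both satisfy (12), with $CM$ in place of $M$. The Green function estimate, summed over dyadic annuli, gives
$$\operatorname{av}_{B(x,\rho)}|\nabla v|\le C\int_X\frac{|\Delta v|}{(\rho+d(x,\cdot))^{m-1}}\le\frac{CM}{\rho}(1+R/\rho).$$
Take $\rho=c\,\ell(x)$. For test forms $\phi$ supported in $B=B(x,\rho)$, we obtain
$$|\operatorname{av}_B\langle\eta,\phi\rangle|\le CM\rho^{-2}(1+R/\rho)\sup(|\phi|+\rho|\nabla\phi|).$$
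The rescaled ball has bounded geometry. Interior estimates for the harmonic form $\eta$ now give the bound at $x$. ∎

**Proof of Theorem B.** Nef classes of positive volume are big [DP], and the big cone is open and convex. So we may assume that $\mathcal K$ is convex, and there is $c>0$ such that $\beta-c[\vartheta]$ is pseudoeffective for every $\beta\in\mathcal K$.

Let $\beta\in\mathcal K$ be Kähler, and choose a smooth representative $\eta_\beta\le C\vartheta$. There are functions $\varphi,\psi$ with supremum $0$ such that
$$\omega_\beta=\eta_\beta+dd^c\varphi,\qquad\eta_\beta+dd^c\psi\ge c\vartheta.$$
Both are $C\vartheta$-plurisubharmonic. By the Hörmander–Tian estimate, $\int(e^{-\epsilon\varphi}+e^{-\epsilon\psi})\,d\mu\le C$ for a uniform $\epsilon>0$. Jensen's inequality and the lower bound on volumes of balls give
$$\operatorname{av}_{B(x,2\rho)}|\psi-\varphi|\le C\log(2D/\rho).$$
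Take the trace of $c\vartheta\le\omega_\beta+dd^c(\psi-\varphi)$ and test against a cutoff. This yields
$$\rho^2\operatorname{av}_{B(x,\rho)}\operatorname{tr}_{\omega_\beta}\vartheta\le C\log(2D/\rho)\le C\log(1/t)\,(1+\sqrt t/\rho).$$
By Lemma 2, the segment from $\beta$ to $\beta'$ satisfies (3) with $r=C\sqrt{t\log(1/t)}$. Proposition 1(b) completes the proof. ∎

## 5. Holomorphic functions on $Y$ at all scales

We now work in the setting of Theorem A. Constants may depend on $(X,\pi,L)$.

**Lemma 3.** *Fix a Kähler class $\beta$, and let $\beta_s=(1-s)\alpha+s\beta$. Then $E(\beta_s)\to0$ as $s\to0$.*

*Proof.* Let $X^\circ=\pi^{-1}(Y_{\rm reg})$. By smooth convergence, any sequence $d_{\beta_{s_i}}$ with $s_i\to0$ subconverges locally uniformly on $X^\circ\times X^\circ$ to a pseudometric $d_\infty\le d_Y$. By the lower bound on volumes of balls, for each $\epsilon>0$ some compact subset of $X^\circ$ is $\epsilon$-dense for all the $d_{\beta_s}$.

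The completion of $(X^\circ,d_\infty)$ is therefore the Gromov–Hausdorff limit, and so it is isometric to $Y$. A $1$-Lipschitz surjection of a compact metric space onto itself is an isometry. Hence $d_\infty=d_Y$.

Finally, the uniform bound on potentials [EGZ] and the Schwarz lemma give $\omega_{\beta_s}\ge c\,\pi^*\omega_{FS}$, as in [S1, S2]. Since $d_Y$ induces the usual topology, the maps $\pi:X_{\beta_s}\to(Y,d_Y)$ are uniformly equicontinuous. The convergence is thus uniform on $X\times X$. ∎

By Lemma 3, the gradient estimate for holomorphic functions passes from $X_{\beta_s}$ to $Y$. So do the mean value and weak Harnack inequalities for plurisubharmonic and plurisuperharmonic functions.

By a diagonal argument, every pointed limit $Z$ of enlargements of $Y$ is a noncollapsed limit of Ricci-flat Kähler manifolds. By [CC, CN], its singular set is closed and has codimension at least four, and the convergence is smooth on its regular set. Almost every pair of regular points is joined by a minimal geodesic in the regular set. We call $Z$ a *limit cone* if it is a metric cone with vertex at the base point.

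**Lemma 4.** *The degree of a nonzero homogeneous holomorphic function on a limit cone is an algebraic number. The volume densities of limit cones form a finite set.*

*Proof.* A limit cone $\mathcal C$ is its own tangent cone at the vertex. Liu and Székelyhidi [LS, Theorem 1, Corollary 2 and the discussion following it], extending [DS2], show that homogeneous holomorphic functions embed $\mathcal C$ as a normal affine variety, and that the degrees are algebraic.

For the second assertion, we check that $\mathcal C$ is a Fano cone with a Ricci-flat Kähler cone metric in the sense of [LX, §5.2]. The coordinate functions are locally Lipschitz, so the metric singular set has zero Euclidean $(2n-2)$-dimensional measure. The limiting parallel holomorphic volume form therefore extends without zeros to the smooth locus of the variety. It has locally finite volume on $\mathcal C$, so $\mathcal C$ is klt.

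In a chart of the smooth locus, the Lipschitz bound and the volume equation make the metric uniformly equivalent to the Euclidean one. The squared radius is thus a plurisubharmonic solution, with bounded Laplacian, of a smooth nondegenerate Monge–Ampère equation. So it is smooth there [Wa]. By continuity and homogeneity, it is comparable to a reference squared radius function.

By [LX, Theorem 5.5 and its corollary], $\mathcal C$ is K-semistable, and its density is $n^{-n}$ times the local volume of its vertex. Local volumes of $n$-dimensional klt singularities accumulate only at $0$ [XZ]. Our densities lie in a fixed interval $[c,1]$, so there are finitely many. ∎

### Sections

Let $h$ be a Hermitian metric on $L$ with curvature $\omega_Y$. Its local weights are bounded. Measure sections of $L^k$, and distances, using $h^k$ and $k\omega_Y$. The following standard estimates hold uniformly in $k$; see [S2, Sz] and [De].

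* **(S1)** Holomorphic sections satisfy $\sup(|\sigma|+|\nabla\sigma|)\le C\|\sigma\|_{L^2}$ and $\sup_{B(y,1)}|\sigma|\le C\|\sigma\|_{L^2(B(y,2))}$.
* **(S2)** On $Y_{\rm reg}$, the equation $\bar\partial u=v$ with $\bar\partial v=0$ has a solution with $\|u\|_{L^2}\le C\|v\|_{L^2}$. This remains true with a singular weight, provided the total curvature is at least $k\omega_Y/2$.

We also need the Donaldson–Sun partial $C^0$ estimate [DS1]. It is adapted to $Y$ in [S2], and the uniformity in $k$ is as in [KZ].

* **(S3)** There are $m_0\in\mathbb N$ and $b_0\in(0,1)$ with the following property. For all $y\in Y$ and $k\in m_0\mathbb N$, some $\sigma\in H^0(Y,L^k)$ with $\|\sigma\|_{L^2}=1$ satisfies $|\sigma|\ge b_0$ on the $k\omega_Y$-ball $B(y,b_0)$.

We recall why the constants in (S3) are uniform. By (S1) and taking powers, it suffices to find, for each $(y,k)$, a unit section of some $L^{jk}$ with $j$ bounded and $|\sigma(y)|$ bounded below. If this failed, there would be $(y_i,k_i)$ at which the Bergman density of $L^{jk_i}$ tends to $0$ for every fixed $j$. Take a limit of $(Y,k_i\omega_Y,y_i)$ and a tangent cone at its base point. The construction in [DS1, §3] cuts off the Gaussian section on this cone, transplants it to $L^{jk_i}$ for a suitable fixed $j$, and corrects it to a holomorphic section bounded below at $y_i$. It uses only smooth convergence on the regular sets, the codimension of the singular sets, (S1) and (S2). This is a contradiction.

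**Lemma 5.** *There are $r_1,b_1>0$ with the following property. If $R\le r_1$ and $R/8\le d_Y(y,y')\le2R$, then some holomorphic function $\phi$ on $B(y,4R)$ satisfies $|\phi|\le1$, $\phi(y)=0$ and $|\phi(y')|\ge b_1$.*

*Proof.* Choose $k\in m_0\mathbb N$ with $4R\le b_0k^{-1/2}\le8R$, and let $\sigma$ be the section given by (S3) at $y$.

For the metric $jk\omega_Y$, the points $y,y'$ are at distance at least $c\sqrt j$. Take the sections of $L^{jk}$ given by (S3) at $y$ and at $y'$. Multiply them by cutoffs with disjoint supports and gradient $O(j^{-1/2})$, and correct them by (S2). For a fixed large $j$, (S1) shows that the resulting holomorphic sections $\sigma_1,\sigma_2$ are uniformly bounded and satisfy
$$|\sigma_1(y)|,\ |\sigma_2(y')|\ge b_0/2,\qquad|\sigma_1(y')|,\ |\sigma_2(y)|\le b_0/4.$$
The map $H=(\sigma_1,\sigma_2)/\sigma^j$ is uniformly bounded on $B(y,4R)$, and $|\det(H(y),H(y'))|\ge c$. Hence $|H(y')-H(y)|\ge c'$. Take for $\phi$ a multiple of a component of $H-H(y)$. ∎

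### The doubling estimate

From now on, let $\vartheta$ be the Fubini–Study form defined by a basis of sections of a very ample bundle $A$ on $X$. By Kodaira's lemma, some $\pi^*L^{k_0}\otimes A^{-1}$ has a nonzero section. Multiplying the basis by it gives a tuple $S$ of elements of $H^0(X,\pi^*L^{k_0})=H^0(Y,L^{k_0})$.

Cover $Y$ by finitely many open sets, each relatively compact in an affine open set on which $L$ is trivialized. Choose $r_0\le r_1$ so that each ball $B(y,10r_0)$ lies in one of them, and fix one such set for each $y$. There $S$ is a vector-valued holomorphic function $f$, and
$$C^{-1}|f|\le|S|_h\le C|f|,\qquad dd^c\log|f\circ\pi|^2\ge\vartheta.\tag{13}$$
For $\rho\le r_0$, define
$$I(y,\rho)=\operatorname{av}_{B(y,\rho)}|f|^2,\qquad N(y,\rho)=\frac{I(y,\rho)}{I(y,\rho/2)}.$$
Let $\Theta(y,\rho)$ be the ratio of $\mathrm{vol}\,B(y,\rho)$ to the Euclidean volume. It is nonincreasing in $\rho$.

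Call a sequence $(y_i,\rho_i)$ *controlled* if $N(y_i,\rho_i)$ is bounded. Along a subsequence, $(Y,\rho_i^{-1}d_Y,y_i)$ then converges to some $(Z,z)$. The functions $f_i=f/I(y_i,\rho_i/2)^{1/2}$ converge locally uniformly on $B(z,1)$ to a function $f_\infty$. It is harmonic, holomorphic on the regular set, and not identically zero on $B(z,\frac12)$. By analytic continuation along geodesics, it vanishes on no open subset of $B(z,\frac12)$.

The next lemma is the three-annulus argument of [DS2].

**Lemma 6.** *For each transcendental $p>0$ there is $\epsilon>0$ with the following property. If $\Theta(y,\epsilon\rho)-\Theta(y,\rho/\epsilon)\le\epsilon$ and $N(y,\rho)\le4^p$, then $N(y,\rho/2)\le4^p$.*

*Proof.* Otherwise, counterexamples with $\epsilon\to0$ form a controlled sequence. Its limit has constant volume ratio, so it is a limit cone [CC]. Expanding $f_\infty$ in homogeneous harmonic functions gives
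$$I_\infty(\rho):=\operatorname{av}_{B(z,\rho)}|f_\infty|^2=\sum_jc_j\rho^{2d_j},\qquad c_j\ge0.$$
We have $I_\infty(1)\le4^p$, $I_\infty(\frac12)=1$ and $I_\infty(\frac14)\le4^{-p}$. So equality holds in the Cauchy–Schwarz inequality $I_\infty(\frac12)^2\le I_\infty(1)I_\infty(\frac14)$. Thus $f_\infty$ is homogeneous of degree $p$, contradicting Lemma 4. ∎

**Lemma 7.** *The limit of a controlled sequence vanishes to finite order at $z$: there are $c,q>0$ such that $\operatorname{av}_{B(z,\rho)}|f_\infty|^2\ge c\rho^q$ for small $\rho$.*

*Proof.* Let $T$ be large, and let $k_i\in m_0\mathbb N$ be minimal with $k_i^{1/2}\rho_i\ge4T$. Work with the metrics $k_i\omega_Y$. After passing to a subsequence, this only rescales $Z$ by a constant. Below, $C$ is independent of $T$.

Let $\sigma_i$ be the section given by (S3) at $y_i$. Multiply a radial cutoff of gradient $O(1/T)$ by a cutoff that removes the singular set, which has zero capacity. This gives a function compactly supported in the regular part of $B(z,T)$, whose transplants $\zeta_i$ satisfy
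$$\int|\bar\partial(\zeta_i\sigma_i)|^2+\int_{B(y_i,2)}|(1-\zeta_i)\sigma_i|^2\le CT^{-2}.$$

Put $W_i=\big(|S|_h^2/I(y_i,\rho_i/2)\big)^{-a}$, which is comparable to $|f_i|^{-2a}$. Near the supports of the $\zeta_i$, the convergence is smooth and $f_\infty$ vanishes on no open set. So for some $a_0>0$, the integrals of $|f_i|^{-2a_0}$ over these supports are bounded, by the local Hörmander–Skoda estimate.

Choose $a>0$ small, depending on $T$ and the sequence. Then $W_i\ge\frac12$ on $B(y_i,2)$, and $h^{k_i}W_i$ has curvature at least $k_i\omega_Y/2$. Hölder's inequality also gives
$$\int|\bar\partial(\zeta_i\sigma_i)|^2W_i\le CT^{-2}.$$
By (S2) and normality, there are holomorphic sections $\sigma_i'=\zeta_i\sigma_i-u_i$ with $\int|u_i|^2W_i\le CT^{-2}$. Hence $\|\sigma_i'-\sigma_i\|_{L^2(B(y_i,2))}\le C/T$.

For $T$ large, (S1) gives $|\sigma_i'|\ge b_0/2$ on $B(y_i,b_0)$. Since $\int|\sigma_i'|^2W_i$ is bounded, so is $\int_{B(y_i,b_0)}W_i$. By Fatou's lemma, $|f_\infty|^{-2a}$ is integrable near $z$. Jensen's inequality gives the claim with $q=m/a$. ∎

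The next proof is an induction on bubbles, in the spirit of [Su].

**Proposition 8.** *$N(y,\rho)\le C$ for all $y\in Y$ and $\rho\le r_0$.*

*Proof.* It suffices to treat dyadic radii $2^{-j}r_0$. Suppose that $N(y_i,\tau_i)\to\infty$, with $\tau_i$ dyadic. Consider controlled sequences $(y_i,\rho_i)$ with dyadic $\rho_i\ge\tau_i$. One exists, namely $\rho_i=r_0$, because $\mu\{|S|_h<c\}\to0$ as $c\to0$.

Take any such sequence, with limit $(Z,z,f_\infty)$, and let $\Theta_*$ be the density of $Z$ at $z$. We will construct another, along a subsequence, whose limit has strictly larger density. Repeating this contradicts Lemma 4.

By Lemma 7, there is a transcendental $p$ such that the doubling ratio of $f_\infty$ at radius $2^{-j}$ is less than $4^p$ for infinitely many $j$. Let $\epsilon$ be given by Lemma 6. Fix such a $j\ge1$ so large that, for all large $i$,
$$N(y_i,2^{-j}\rho_i)\le4^p,\qquad\Theta(y_i,2^{-j}\rho_i/\epsilon)\ge\Theta_*-\epsilon/2.$$
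For each fixed $l\ge0$, the sequence $N(y_i,2^{-l}\rho_i)$ is bounded, so $\tau_i/\rho_i\to0$. Hence there is a largest dyadic $\rho_i'\le2^{-j}\rho_i$ with $N(y_i,\rho_i'/2)>4^p$. It satisfies $\rho_i'\ge\tau_i$ and $N(y_i,\rho_i')\le4^p$.

Thus $(y_i,\rho_i')$ is controlled. By Lemma 6,
$$\Theta(y_i,\epsilon\rho_i')>\Theta(y_i,\rho_i'/\epsilon)+\epsilon\ge\Theta_*+\epsilon/2.$$
So its limit has density at least $\Theta_*+\epsilon/2$. ∎

**Corollary 9.** *The function $\psi=\log|S|_h^2$ satisfies $\operatorname{av}_B|\psi-\operatorname{av}_B\psi|^m\le C$ on every ball $B\subset Y$.*

*Proof.* For $\rho\le r_0/8$, Proposition 8 and the mean value inequality give
$$M:=\sup_{B(y,4\rho)}|f|\le C\sup_{B(y,\rho)}|f|.$$
Weak Harnack, applied to $\log(M/|f|)\ge0$, bounds its average over $B(y,\rho)$. By (13), $\psi$ has bounded mean oscillation on small balls. It does on large balls because $\psi\in L^1$. Now apply the John–Nirenberg inequality on the doubling space $Y$. ∎

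## 6. Proof of Theorem A

**Parts (1) and (2).** Let $\beta_s=(1-s)\alpha+s\beta$, and abbreviate $\omega_s$, $d_s$, $B_s$ and $E(s)$. Put
$$R=\Lambda\sqrt t,\qquad r=\kappa R.$$
We will choose $\kappa$ small, then $\Lambda$ large, and then $t_0$ so small that $R\le r_0$. The function $E(s)$ is continuous on $(0,1]$ and tends to $0$ as $s\to0$, by Lemma 3. So part (1) follows from this claim:

> If $E\le R$ on $(0,s_1]$, then $E(s_1)\le R/2$.

Let $s\le s_1$ and $\rho\le r_0$. Then $B_s(x,2\rho)\subset\pi^{-1}(B)$, where $B=B(\pi x,2\rho+R)$. The ratio of their $\mu$-measures is at most $C(1+R/\rho)^m$. By Corollary 9, (13) and Hölder's inequality,
$$\operatorname{av}_{B_s(x,2\rho)}\big|\log|f\circ\pi|^2-\operatorname{av}_B\psi\big|\le C(1+R/\rho).$$
Take the $\omega_s$-trace of the last inequality in (13) and test against a cutoff. This gives (12) with $M=C$. For $\rho\ge r_0$, (12) follows from the cohomological bound on $\int\vartheta\wedge\omega_s^{n-1}$. Lemma 2 now yields
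$$|\dot g_s|\le C_3t\,(\ell_s^{-2}+R\ell_s^{-3}),$$
with $C_3$ independent of $\kappa$ and $\Lambda$. If $\kappa^3\Lambda^2\ge C_3$, this implies (3).

Choose $s_0<s_1$ with $E(s_0)\le r$, and apply Proposition 1 on $[s_0,s_1]$. We get a set $G$ that is $C_4r$-dense for $d_{s_1}$, with
$$|d_{s_1}-\pi^*d_Y|\le(C_4+1)r\quad\text{on }G\times G.$$
Here $C_4=C_4(n,D)$.

It remains to control points outside $G$. Given $x\in X$, choose $x'\in G$ with $d_{s_1}(x,x')\le C_4r$. For $\kappa$ small, this is at most $R$, so $d_Y(\pi x,\pi x')\le2R$.

Suppose that $d_Y(\pi x,\pi x')\ge R/8$, and take $\phi$ from Lemma 5. The function $\phi\circ\pi$ is holomorphic and bounded by $1$ on $B_{s_1}(x,3R)$. The Cheng–Yau estimate gives $b_1\le CC_4\kappa$, which is false for $\kappa$ small.

So $d_Y(\pi x,\pi x')<R/8$. For $\kappa$ small, the triangle inequality gives
$$E(s_1)\le(3C_4+1)r+R/4\le R/2.$$
This proves the claim and part (1).

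We now know that (3) holds on all of $(0,1]$ with $r=C\sqrt t$. Apply Proposition 1(a) on $[s_0,1]$ and let $s_0\to0$. Smooth convergence over $Y_{\rm reg}$ gives $\liminf\ell_{s_0}\ge\ell_Y$, and part (2) follows.

**Part (3).** Let $y=\pi(W)$ and $R=E(\beta)>0$. We may assume $R\le r_0$, since otherwise the inequality is trivial.

The functions in Lemma 5 are $C/R$-Lipschitz on $B(y,2R)$. Apply the lemma to the points of a $cR$-net of the sphere $\{d_Y(y,\cdot)=R\}$. The net has bounded cardinality. We obtain a holomorphic map $F:B(y,4R)\to\mathbb C^N$ with
$$F(y)=0,\qquad|F|\le C,\qquad|F|\ge b_1/2\ \text{ on the sphere}.$$
Its zero set in $B(y,R)$ is a compact analytic subset of an affine variety, and hence is finite.

Pull $F$ back to $X$. Choose a regular value $b_2\in(b_1/8,b_1/4)$ of $|F|$, and put
$$U=\pi^{-1}B(y,R)\cap\{|F|<b_2\}.$$
Then $|F|=b_2$ on $\partial U$, and $W$ is an irreducible component of $F^{-1}(0)\cap U$.

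For $x\in U$ we have $B_\beta(x,R)\subset\pi^{-1}B(y,3R)$. So $|dF|_{\omega_\beta}\le C/R$ on $U$, by Cheng–Yau. Also $\mathrm{vol}_\beta(U)\le CR^{2n}$. By Stokes' theorem,
$$\int_U\omega_\beta^k\wedge\big(dd^c\log(|F|^2+\epsilon)\big)^{n-k}=(b_2^2+\epsilon)^{k-n}\int_U\omega_\beta^k\wedge(dd^c|F|^2)^{n-k}\le CR^{2k}.$$
Let $\epsilon\to0$. Away from the other components of $F^{-1}(0)$, the positive forms $(dd^c\log(|F|^2+\epsilon))^{n-k}$ converge to $(dd^c\log|F|^2)^{n-k}$. This current dominates $[W]$, by King's formula (see [De, Chapter III]). Therefore $\int_W\beta^k\le CR^{2k}$.

For the last assertion of the theorem, note that $\int_W(\alpha+t\gamma)^k=t^k\int_W\gamma^k$. If $\pi$ is not an isomorphism, a positive-dimensional fibre exists by Zariski's main theorem. ∎

## 7. Proof of Corollary C

The upper bound is Theorem A(1). For the lower bound, we use that $\omega_Y$ is asymptotic at each node, with all derivatives, to the Stenzel cone $\mathcal C$. This is due to Hein–Sun [HS] for smoothable $(Y,L)$, and to J. Zhang [JZ] in general.

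Suppose that $d_{GH}(X_{\alpha+t_i\gamma},Y)=o(\sqrt{t_i})$ for some $t_i\to0$. Put $\tilde\omega_i=t_i^{-1}\omega_{\alpha+t_i\gamma}$. Then there are points $x_i$ such that $(X,\tilde\omega_i,x_i)$ converges to $\mathcal C$, based at its vertex. The convergence is smooth away from the vertex.

The points $\pi(x_i)$ lie within $O(\sqrt{t_i})$ of the nodes. Otherwise, a subsequence of $(Y,t_i^{-1}\omega_Y,\pi x_i)$ would converge to $\mathbb R^6$. By Theorem A(1), $\mathcal C$ would then be at finite pointed Gromov–Hausdorff distance from $\mathbb R^6$. By scaling it would be isometric to $\mathbb R^6$, which is false.

Pass to a subsequence with a fixed nearby node, and let $\Gamma$ be its exceptional curve. The link is an $S^3$-bundle over $\Gamma$, so it contains a $2$-cycle homologous to $\Gamma$. Dilate this cycle to a cycle $\Sigma_i$ at distance about $\Lambda\sqrt{t_i}$ from the node, where $\Lambda$ is large and fixed. By Theorem A(1) and (2), the $\Sigma_i$ have bounded $\tilde\omega_i$-area and stay in a fixed annulus about $x_i$.

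On annuli, $\tilde\omega_i$ subconverges smoothly to a parallel $2$-form $\omega_\infty$ on $\mathcal C$. This form is exact, since $d(\iota_{r\partial_r}\omega_\infty)=2\omega_\infty$. Hence $\int_{\Sigma_i}\tilde\omega_i\to0$. But this integral equals $\gamma\cdot\Gamma>0$, a contradiction. ∎
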